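\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}{Problem}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title[Smooth finiteness theorems for four-manifolds]
{Smooth finiteness theorems for four-manifolds without lower curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that closed orientable Riemannian $4$-manifolds with sectional curvature bounded above, injectivity radius bounded below, and volume bounded above fall into finitely many diffeomorphism types. We obtain the same conclusion with no curvature assumption when the convexity radius is bounded below. We also give a criterion for smooth finiteness in terms of a Morse function and a good cover.
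\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}

Cheeger's finiteness theorem \cite{cheeger} implies that there are only finitely many diffeomorphism types of closed Riemannian $n$-manifolds with bounded sectional curvature and
\begin{equation}
\inj M \ge r, \qquad \vol M \le \Lambda, \tag{$\ast$}\label{eq:star}
\end{equation}
where $r,\Lambda>0$ are given. Anderson and Cheeger \cite{ac} showed that a lower Ricci curvature bound is enough. Under \eqref{eq:star} alone, Yamaguchi \cite{yamaguchi} proved finiteness of homotopy types. Grove, Petersen, and Wu \cite{gpw} then proved finiteness of homeomorphism types for $n\ge4$, and of diffeomorphism types for $n\ge5$. Quantitative results on Betti numbers and finite domination are given in \cite{chen1,chen2}.

In \cite{gpw}, smooth finiteness is deduced from the fact that a closed topological manifold of dimension at least five has finitely many smooth structures. This fails in dimension four (see e.g.\ \cite{fs}), and that dimension was left open. Smooth finiteness for non-collapsed $4$-manifolds of bounded diameter has since been established by Cheeger and Naber \cite{cn} under two-sided Ricci curvature bounds, and by Pro and Wilhelm \cite{pw} under a lower sectional curvature bound. Under an \emph{upper} sectional curvature bound, Lytchak and Nagano \cite{ln} proved a topological stability theorem. To our knowledge, it has remained unknown whether \eqref{eq:star} and an upper curvature bound allow infinitely many smooth structures on a single $4$-manifold, such as the $K3$ surface.

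This question is related to the volume pinching theorems of Nagano \cite{nagano} for $\CAT(1)$ spaces. There, the lower bound for the volume of balls limits the number of separated points, and a manifold of small volume is recognized from the resulting cover by two balls. In dimension three, the appendix of \cite{nagano} avoids the Poincar\'e conjecture by slicing these balls into distance spheres and using the topology of surfaces. We use the same packing step for arbitrary volume, and our proof resembles this slicing argument, one dimension higher. We slice a $4$-manifold by the boundaries of growing unions of a bounded number of convex sets, and we use the topology of $3$-manifolds in place of smoothing theory.

\subsection{Main results}

All $4$-manifolds in our statements are smooth and connected. We answer the question above for orientable manifolds:

\begin{thm}\label{thm:upper}
For all $K\in\R$ and $r,\Lambda>0$, there are only finitely many diffeomorphism types of closed orientable Riemannian $4$-manifolds $M$ with
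\[
\sec M\le K, \qquad \inj M\ge r, \qquad \vol M\le\Lambda .
\]
\end{thm}

\begin{rem}
A closed Riemannian manifold is $\CAT(1)$ precisely when $\sec\le1$ and $\inj\ge\pi$. Hence, along any sequence of pairwise non-diffeomorphic closed orientable $4$-manifolds, such as the exotic $K3$ surfaces of \cite{fs}, the infimum of the volumes of Riemannian $\CAT(1)$ metrics tends to infinity. Theorem \ref{thm:upper} also gives smooth finiteness for closed orientable non-positively curved $4$-manifolds with bounded ratio $\vol/\operatorname{sys}^4$, since their systole equals twice their injectivity radius.
\end{rem}

Let $\conv M$ denote the convexity radius of $M$. Theorem \ref{thm:upper} is a special case of the following curvature-free statement:

\begin{thm}\label{thm:conv}
For all $r,\Lambda>0$, there are only finitely many diffeomorphism types of closed orientable Riemannian $4$-manifolds $M$ with $\conv M\ge r$ and $\vol M\le\Lambda$.
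\end{thm}

A finite open cover is \emph{good} if its members and all their non-empty intersections are contractible. A \emph{Morse system of size at most $C$} on a closed $4$-manifold $M$ consists of the following data.
\begin{enumerate}
\item[(M1)] A Morse function $F\colon M\to\R$ with at most $C$ critical points, whose values at distinct critical points differ by more than $20$.
\item[(M2)] For each critical point of index $2$, with value $t$, a smoothly embedded \emph{handle chart}
$\{(z,w)\in\R^2\times\R^2 : |z|^2\le20,\ |w|\le1\}$
on which
\[
F=t-|z|^2+\sigma|w|^2
\]
for some $\sigma\in(0,1)$. Put $\rho=|w|^2$ on the chart and $\rho=1$ elsewhere. This function is continuous on $\{F>t-10\}$.
\item[(M3)] A good cover of $M$ with at most $C$ members. The oscillation of $F$ is less than $1/100$ on every member. For each handle chart, the oscillation of $\rho$ is less than $1/100$ on every member contained in $\{F>t-10\}$.
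\end{enumerate}
No smooth regularity is required of the members of the cover. Theorem \ref{thm:conv} is the combination of the next two results.

\begin{thm}\label{thm:exist}
For every $\Lambda>0$ there exists $C$ such that every closed Riemannian $4$-manifold $M$ with $\conv M>100$ and $\vol M\le\Lambda$ has a Morse system of size at most $C$.
\end{thm}

\begin{thm}\label{thm:criterion}
For every $C$, only finitely many diffeomorphism types of closed orientable $4$-manifolds have a Morse system of size at most $C$.
\end{thm}

\subsection{Outline}

Section 2 collects the known results that we use.

In Section 3, we prove Theorem \ref{thm:exist}. The function $F$ is a smoothed minimum of a bounded number of uniformly convex functions. The Morse theory of such minima goes back to Gershkovich and Rubinstein \cite{gr}, and the cores of our handles are Pareto sets in the sense of Smale \cite{smale}. As we have no upper bound on Hessians, the Morse charts may be arbitrarily thin. The main step is to show that a homeomorphism of small displacement nevertheless takes a neighborhood of definite thickness of each $2$-dimensional core onto a standard thin one.

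In Section 4, we prove a finiteness statement for $3$-manifolds with marked fundamental groups.

In Section 5, we prove Theorem \ref{thm:criterion} and deduce the other theorems. The nerve of the cover determines the fundamental groups of the regular levels and of the exteriors of the attaching circles, together with the maps between them. Here we use a sandwich argument familiar from persistent topology \cite{cl}. These groups determine the handle attachments up to finite ambiguity.

\subsection{Problem}

Our results leave two parts of the four-dimensional finiteness problem open.

\begin{prob}
Does Theorem \ref{thm:conv} hold with $\inj M$ in place of $\conv M$? Does it hold for non-orientable manifolds?
\end{prob}

The injectivity radius does not bound the convexity radius from below \cite{dibble}. Orientability is not used in Theorem \ref{thm:exist}. It is needed for the results on $3$-manifolds that enter Theorem \ref{thm:criterion}.

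\section{Preliminaries}

\subsection{Convexity radius and volume}

Let $M$ be a closed Riemannian manifold, and let $U_r(p)$ denote the open ball of radius $r$ about $p$. A subset is \emph{convex} if any two of its points are joined by a unique minimal geodesic of $M$, and this geodesic stays in the subset. The number $\conv M$ is the supremum of all $r$ such that every open ball of radius at most $r$ is convex.

We have $\conv M\le\inj M$. If $\sec M\le K$ with $K>0$, then
\begin{equation}\label{eq:whitehead}
\conv M\ge\tfrac12\min\{\inj M,\ \pi/\sqrt K\}
\end{equation}
(see \cite{dibble}). For $r<\conv M$, the function $d(p,\cdot)^2$ is smooth on $U_r(p)$ and has non-negative Hessian there. Indeed, $\Hess d(p,\cdot)$ has the radial direction in its kernel, and it is non-negative on the tangent spaces of the distance spheres because the balls are convex.

The following estimate \cite[Proposition 14]{croke} takes the place of the Bishop--G\"unther comparison used in \cite{nagano}.

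\begin{prop}[\cite{croke}]\label{prop:croke}
There is $v>0$ such that every closed Riemannian $4$-manifold $M$ satisfies $\vol U_r(p)\ge vr^4$ for all $p\in M$ and $r\le\frac12\inj M$.
\end{prop}

Suppose that $\conv M>100$ and $\delta\le1$. The open $\delta$-balls about the points of a maximal $\delta$-separated set form a good cover of $M$. By Proposition \ref{prop:croke}, their number is at most
\begin{equation}\label{eq:packing}
16\vol M/(v\delta^4).
\end{equation}

\subsection{Good covers}

Let $\mathcal O$ be a subfamily of a good cover of $M$. By the nerve theorem, a partition of unity defines a homotopy equivalence from $\bigcup\mathcal O$ to the nerve of $\mathcal O$. Any two partitions of unity are joined by a linear homotopy, so these equivalences commute up to homotopy with inclusions of subfamilies.

Homomorphisms between fundamental groups of connected spaces are always considered \emph{up to conjugation in the target}, and we omit base points.

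\subsection{Three-manifolds}

In dimension three, isotopy classes of homeomorphisms and of diffeomorphisms correspond bijectively. We therefore state the results below for diffeomorphisms. They depend on Perelman's geometrization theorem.

A compact connected oriented $3$-manifold whose boundary is empty or a torus is a connected sum
\begin{equation}\label{eq:prime}
Q_1\#\cdots\#Q_a\#\,b(\Sph^1\times\Sph^2),
\end{equation}
where each $Q_i$ is irreducible and not simply connected. Each $\pi_1Q_i$ is freely indecomposable, and it is infinite cyclic only if $Q_i$ is a solid torus. A summand with boundary is either a solid torus or has incompressible boundary. See \cite{afw,hempel} for these facts.

Parts (1) and (2) of the next theorem can be found in \cite[Chapters 1 and 2]{afw}. Part (3) follows from asphericity and \cite[Theorem 6.1]{waldhausen}.

\begin{thm}[\cite{afw,waldhausen}]\label{thm:rigid}
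Let $Q,Q'$ be compact connected orientable irreducible $3$-manifolds, and let $\theta\colon\pi_1Q\to\pi_1Q'$ be an isomorphism.
\begin{enumerate}
\item If $Q,Q'$ are closed and $\pi_1Q$ is infinite, then a diffeomorphism induces $\theta$.
\item Only finitely many diffeomorphism types of closed $Q$ have a given finite fundamental group.
\item Suppose that each of $\partial Q,\partial Q'$ is a single incompressible torus. Then every diffeomorphism $\partial Q\to\partial Q'$ compatible with $\theta$ extends to a diffeomorphism inducing $\theta$.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{hw,mccullough}]\label{thm:kernel}
For every closed connected orientable $3$-manifold $N$, the kernel of $\pi_0\operatorname{Diff}(N)\to\operatorname{Out}(\pi_1N)$ is finite.
\end{thm}

Indeed, the orientation-preserving part of the kernel is generated by twists along $2$-spheres \cite[Proposition 2.1]{hw}, and these twists generate a finite product of groups of order two \cite{mccullough}.

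Let $G=G_1*\cdots*G_a*\langle x_1,\dots,x_b\rangle$, where the last factor is free on the $x_l$. We call the following automorphisms \emph{elementary}. Each fixes all the $G_i$ and $x_l$ that it does not explicitly change.
\begin{itemize}
\item Conjugate one $G_i$ by an element of some $G_j$ (possibly $j=i$) or by some $x_l^{\pm1}$.
\item Multiply one $x_l$ on the left or right by an element of some $G_j$ or by $x_k^{\pm1}$, $k\ne l$.
\item Invert or permute the $x_l$.
\end{itemize}
For the free product given by \eqref{eq:prime}, each of these is induced by a diffeomorphism that is the identity near the boundary. One slides a summand or one end of a handle along a loop, or reverses or exchanges handles \cite{hw,mccullough}. We also need the theorem of Fouxe-Rabinovitch:

\begin{thm}[see \cite{gilbert}]\label{thm:fr}
Suppose that every $G_i$ is non-trivial, freely indecomposable, and not infinite cyclic. Then $\operatorname{Aut}G$ is generated by the elementary automorphisms, the automorphisms of the individual $G_i$, and the permutations of isomorphic $G_i$.
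\end{thm}

\section{Morse systems from volume bounds}

In this section, $M$ is a closed Riemannian $4$-manifold with $\conv M>100$ and $\vol M\le\Lambda$. A constant is \emph{uniform} if it is positive and depends only on $\Lambda$.

\subsection{Uniformly convex functions}

Let $p_1,\dots,p_\ell$ be a maximal $1$-separated set, and put $D_i=U_{10}(p_i)$. By \eqref{eq:packing}, we have $\ell\le L$ for a uniform integer $L$.

\begin{lem}\label{lem:convex}
There are a uniform $\kappa$ and smooth functions $u_1,\dots,u_\ell$ on $M$ with the following properties.
\begin{enumerate}
\item $d(p_i,\cdot)^2\le u_i\le d(p_i,\cdot)^2+1$ on $D_i$, and $u_i\ge100$ outside $D_i$.
\item $|\nabla u_i|\le21$ and $\Hess u_i>0$ on $D_i$.
\item If $o$ is the midpoint of $x,x'\in D_i$, then
\[
u_i(x)+u_i(x')-2u_i(o)\ge\kappa\,d(x,x')^6.
\]
\end{enumerate}
\end{lem}

\begin{proof}
On $U_{11}(p_i)$ put
\[
u_i(x)=d(p_i,x)^2+\frac1{1000\Lambda}\int_{U_{20}(p_i)}d(x,y)^2\,dy,
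\]
and interpolate with the constant $100$ outside $\overline{D_i}$. Property (1) and the gradient bound are immediate. All the squared distance functions involved are convex on $D_i$, and $\Hess d(\cdot,y)^2$ is positive definite at $x$ when $y$ is near $x$. This proves (2).

Let $l=d(x,x')$. For $y\in U_{l/8}(o)\subset U_{20}(p_i)$ we have
\[
d(x,y)^2+d(x',y)^2-2d(o,y)^2\ge2(3l/8)^2-2(l/8)^2=l^2/4 .
\]
Thus (3) follows from Proposition \ref{prop:croke}.
\end{proof}

For a non-empty index set $I$, put $D_I=\bigcap_{i\in I}D_i$. Let $\varphi$ be the maximum, or a convex combination, of functions $u_i+b_i$, $i\in I$, with constants $|b_i|\le2$. Then $\varphi$ satisfies (3) on the convex set $D_I$. Hence, if $y$ minimizes $\varphi$ on $D_I$, then
\begin{equation}\label{eq:growth}
\varphi(x)-\varphi(y)\ge\kappa\,d(x,y)^6\qquad(x\in D_I).
\end{equation}

Now let $\varphi$ be the maximum. A \emph{multiplier} at $x\in D_I$ is a probability vector $(\lambda_i)_{i\in I}$ that is supported on the indices attaining the maximum at $x$ and satisfies $\sum\lambda_i\nabla u_i(x)=0$. If $\min_M\varphi\le9$, then the minimum is attained at a unique point, which lies in $D_I$. This point has a multiplier, since otherwise some direction would decrease all the functions attaining the maximum.

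Conversely, a point $x$ with a multiplier $\lambda$ minimizes $\sum\lambda_iu_i$ on $D_I$ by convexity. If also $\varphi(x)\le9$, it therefore minimizes $\varphi$ on $M$. The same holds for the maximum over the support of $\lambda$.

\subsection{Generic constants}

For $c\in[0,1]^\ell$ put
\[
f_i=u_i+c_i,\qquad f=\min_if_i,\qquad m_I=\min_M\max_{i\in I}f_i .
\]
Then $0\le f\le3$, and $f$ is $21$-Lipschitz. When $m_I\le3$, we write $x_I$ for the point at which $m_I$ is attained.

We call $I$ \emph{essential} if $m_I\le3$ and $m_J<m_I$ for every non-empty $J\subsetneq I$. In this case every multiplier at $x_I$ has support $I$. In particular, $f_i(x_I)=m_I$ for all $i\in I$.

\begin{lem}\label{lem:generic}
There are a uniform $\eta<1$ and a choice of $c$ such that every essential set $I$ satisfies:
\begin{enumerate}
\item $|f_j(x_I)-m_I|\ge\eta$ for all $j\notin I$;
\item $m_J\le m_I-\eta$ for all non-empty $J\subsetneq I$;
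\item $|m_I-m_{I'}|\ge\eta$ for all essential $I'\ne I$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\eta_1=(8L2^L)^{-1}$. Let $\mathcal G$ be the set of $c$ for which $|f_j(x_J)-m_J|\ge\eta_1$ whenever $m_J\le3$ and $j\notin J$. Since $x_J$ and $m_J$ do not depend on $c_j$, each pair $(J,j)$ excludes a set of measure at most $2\eta_1$. Hence $\mathcal G$ has measure at least $3/4$.

Let $c\in\mathcal G$, let $I$ be essential with $|I|\ge2$, and let $J=I-\{j\}$ with $j\in I$. We have $f_j(x_J)\ge m_I>m_J$, and so $f_j(x_J)\ge m_J+\eta_1$. Passing through $p_i$ for some $i\in J$ and then through $x_I$, we find $d(x_J,p_j)\le3\sqrt3$. Thus $x_J\in D_I$. With $l=d(x_I,x_J)$, the gradient bound and \eqref{eq:growth} give
\[
m_I-m_J\ge\max\{\eta_1-21l,\ \kappa l^6\}\ge\eta_2:=\min\{\eta_1/2,\ \kappa(\eta_1/42)^6\}.
\]
If $\lambda$ is a multiplier at $x_I$, then
\[
m_I\le\sum_{i\in I}\lambda_if_i(x_J)\le m_J+102\lambda_j .
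\]
Hence $\lambda_j\ge\eta_3:=\eta_2/102$. This bound is trivially true when $|I|=1$.

Put $\eta=\eta_3/(8\cdot4^L)$. Since $m_J$ is monotone in $J$, both (1) and (2) hold on $\mathcal G$. Consider two distinct sets $I,I'$, named so that there is $j\in I-I'$. On a line parallel to the $j$-th axis, $m_{I'}$ is constant. Let $c,c'\in\mathcal G$ lie on this line with $c_j<c_j'$, and suppose that $I$ is essential for both. Using the multiplier for $c$, we obtain
\[
m_I(c')\ge\sum_{i\in I}\lambda_i\bigl(u_i(x_I(c'))+c_i'\bigr)\ge m_I(c)+\eta_3(c_j'-c_j).
\]
So the points of $\mathcal G$ on the line at which $(I,I')$ violates (3) form a set of diameter at most $2\eta/\eta_3$. Summing over the pairs, we see that (3) fails on a subset of $\mathcal G$ of measure at most $1/4$.
\end{proof}

We fix such a $c$. An essential set $I$ is \emph{critical} if $f(x_I)=m_I$. Put $r=\eta/200$. If $I$ is critical, Lemmas \ref{lem:convex} and \ref{lem:generic} show that on $U_{2r}(x_I)$ we have
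\begin{equation}\label{eq:local}
|f_i-m_I|\le42r\quad(i\in I),\qquad f_j\ge m_I+\eta-42r\quad(j\notin I).
\end{equation}
In particular, these balls are pairwise disjoint by Lemma \ref{lem:generic}(3). We also fix a uniform $\tau\le\eta/1000$ with $2(200\tau/\kappa)^{1/6}\le r/2$.

\subsection{Cores}\label{ss:cores}

Let $I$ be critical, and renumber it as $\{0,\dots,k\}$. Put
\[
B=U_r(x_I),\qquad g=(f_1-f_0,\dots,f_k-f_0).
\]
For $\xi\in(-\eta/2,\eta/2)^k$, set $\xi_0=0$. Let $h(\xi)$ be the minimum of $\max_{i\in I}(f_i-\xi_i)$, and let $y(\xi)$ be the point where it is attained.

We have $h(\xi)>m_I-\eta/2$. By Lemma \ref{lem:generic}(2), the corresponding minimum for a proper subset of $I$ is less than $m_I-\eta/2$. Thus every multiplier $\lambda$ at $y(\xi)$ has support $I$, and
\[
g(y(\xi))=\xi,\qquad f_0(y(\xi))=h(\xi).
\]
The differential $dg$ is surjective at $y(\xi)$. Otherwise there would be a non-trivial relation $\sum a_i\nabla f_i=0$ with $\sum a_i=0$, and adding a multiple of $(a_i)$ to $\lambda$ would give a multiplier of smaller support. It follows that $k\le4$ and that the multiplier $\lambda=\lambda(\xi)$ is unique.

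Since $dg$ is surjective and $\sum\lambda_i\Hess f_i>0$, the implicit function theorem applies to the system
\[
\sum\lambda_i\,df_i(y)=0,\qquad\sum\lambda_i=1,\qquad g(y)=\xi .
\]
Its nearby solutions have positive $\lambda$, so they are the minimum points. Hence $y(\xi)$ and $\lambda(\xi)$ are smooth, the map $y$ is an embedding, and $dh=-\sum_{i\ge1}\lambda_i\,d\xi_i$.

We have $g(B)\subset[-\eta/4,\eta/4]^k$. On $B$ define
\[
q=y\circ g,\qquad e=f_0-h\circ g .
\]
The identities above and \eqref{eq:growth} give
\begin{equation}\label{eq:excess}
f_i=f_i\circ q+e\ \ (i\in I),\qquad de=\sum_{i\in I}(\lambda_i\circ g)\,df_i,\qquad e(x)\ge\kappa\,d(x,q(x))^6.
\end{equation}
The \emph{core} $P=\{x\in B:e(x)=0\}$ is the intersection of $B$ with the image of $y$. It is a $k$-dimensional submanifold, and near $P$ the map $q$ is a submersive retraction onto $P$. On the fiber of $q$ through $y(\xi)\in P$, the function $e$ differs from $\sum\lambda_i(\xi)f_i$ by a constant. Hence $e$ has a non-degenerate minimum at $y(\xi)$ on that fiber.

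\begin{lem}\label{lem:compact}
If $x\in B$ satisfies $f(x)\ge m_I-100\tau$ and $e(x)\le100\tau$, then $d(x,x_I)\le r/2$.
\end{lem}

\begin{proof}
The function $\sum\lambda_i(g(x))f_i$ attains its minimum on $D_I$ at $q(x)$. By \eqref{eq:excess}, this minimum is at least $m_I-200\tau$, while the value at $x_I$ is $m_I$. So \eqref{eq:growth} gives $\kappa\,d(q(x),x_I)^6\le200\tau$. Also $\kappa\,d(x,q(x))^6\le100\tau$. The lemma follows from the choice of $\tau$.
\end{proof}

\subsection{Smoothing the minimum}

For $\eps>0$ and an index set $J$, put
\[
H_J=-\eps\log\sum_{i\in J}\exp(-f_i/\eps),
\]
and write $H_{\rm all}$ for $H_{\{1,\dots,\ell\}}$. If $I$ is critical, then by \eqref{eq:local} the difference $H_I-H_{\rm all}$ tends to $0$ in $C^1$ on $U_{2r}(x_I)$ as $\eps\to0$.

Using cutoff functions independent of $\eps$, we interpolate to obtain a smooth function $H$ that equals $H_I$ on each $U_r(x_I)$ and equals $H_{\rm all}$ outside the balls $U_{2r}(x_I)$. Then $f-\eps\log\ell\le H\le f$, and $H-H_{\rm all}\to0$ in $C^1$. The choice of $\eps$ may depend on $M$.

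\begin{lem}\label{lem:morse}
For small $\eps$, the function $H$ is a Morse function with exactly one critical point for each critical set $I$. This point has index $|I|-1$ and tends to $x_I$ as $\eps\to0$. It lies on the core $P$, it is the only critical point of $H|_P$, and it is a non-degenerate maximum of $H|_P$.
\end{lem}

\begin{proof}
Suppose that, along a sequence $\eps\to0$, there are critical points outside all the balls $U_r(x_I)$. Let $x$ be a limit point. The gradient of $H_{\rm all}$ is a convex combination of the $\nabla f_i$ with weights proportional to $\exp(-f_i/\eps)$. In the limit, some convex combination of the $\nabla f_i(x)$ with $f_i(x)=f(x)$ vanishes. Choose one with minimal support $I$. Then $x=x_I$ and $m_I=f(x)$. An equality $m_J=m_I$ with $J\subsetneq I$ would give a multiplier at $x$ supported in $J$. Hence $I$ is critical, which contradicts $x\notin U_r(x_I)$.

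Now let $I$ be critical, with the notation of Subsection \ref{ss:cores}. On $B$ we have
\begin{equation}\label{eq:split}
H=\psi\circ g+e,\qquad\psi(\xi)=h(\xi)-\eps\log\sum_{i=0}^k\exp(-\xi_i/\eps).
\end{equation}
At a critical point $x\in B$ of $H$, a convex combination of the $\nabla f_i$, $i\in I$, vanishes. It is a multiplier for $\xi=g(x)$, so $x\in P$. Since $de=0$ along $P$, the critical points of $H$ in $B$ are those of $H|_P$. They are given by $d\psi(\xi)=0$, that is, by
\[
\xi_i=\eps\log\bigl(\lambda_0(\xi)/\lambda_i(\xi)\bigr)\qquad(1\le i\le k).
\]
For small $\eps$, the right side is a contraction of $[-\eta/4,\eta/4]^k$. So there is exactly one solution, and it tends to $0$. At this solution,
\[
\Hess\psi=\Hess h-\eps^{-1}(\lambda_i\delta_{ij}-\lambda_i\lambda_j)_{1\le i,j\le k}.
\]
This is negative definite for small $\eps$, because $\lambda_0(0),\dots,\lambda_k(0)$ are positive. Finally, $\Hess e$ has $TP$ in its kernel and is positive definite on the complementary space $\ker dg$. Hence the critical point is non-degenerate of index $k$.
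\end{proof}

\subsection{Proof of Theorem \ref{thm:exist}}

Fix $\eps$ so small that Lemma \ref{lem:morse} holds, that $|H-f|\le\tau/1000$, and that each critical value of $H$ is within $\tau$ of the corresponding $m_I$. Then $F=H/\tau$ has at most $2^L$ critical points. Its critical values are separated as in (M1), by Lemma \ref{lem:generic}(3).

Choose a uniform $s\le\tau$ and then a uniform $\delta\le1$ such that
\[
\omega:=6(2s/\kappa)^{1/6}\le\frac{\tau}{21000},\qquad\delta\le\frac{s}{21000}.
\]

\emph{Step 1: the handle charts.}
Let $I$ be critical with $|I|=3$, and let $t$ be the corresponding critical value of $F$. By Lemma \ref{lem:compact}, the set $P\cap\{F\ge t-30\}$ is compact. By Lemma \ref{lem:morse}, the Morse lemma, and the gradient flow, it is a disc with a coordinate $z$ in which $F=t-|z|^2$.

Apply the Morse lemma with parameters to $e$ on the fibers of $q$. We obtain coordinates $(z,w')$ on a neighborhood of the disc $\{|z|^2\le20\}$ in $B$, in which $q(z,w')=(z,0)$ and $e=|w'|^2$. For small $s_0\in(0,s)$, put $w=w'/\sqrt{s_0}$. By \eqref{eq:split}, the coordinates $(z,w)$ define a handle chart with $\sigma=s_0/\tau$.

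As $s_0\to0$, the compact sets $\{x\in B:F\ge t-15,\ e\le s_0\}$ decrease to the disc $\{|z|^2\le15\}\subset P$. So they lie in the chart when $s_0$ is small. On $\{F>t-15\}$ we then have
\begin{equation}\label{eq:rho}
\rho=\min\{e/s_0,1\}\ \text{ in }B,\qquad\rho=1\ \text{ outside }B.
\end{equation}
We use the same $s_0$ for all such $I$. It need not be uniform.

\emph{Step 2: a flow with short trajectories.}
For $x\in B-P$, let $W(x)$ be the unit tangent vector at $x$ of the geodesic from $q(x)$ to $x$. Convexity and \eqref{eq:excess} give $df_i(W)\ge e(x)/d(x,q(x))$ for all $i\in I$. Therefore
\[
de(W)\ge e(x)/d(x,q(x))>0 .
\]
Choose smooth functions $\chi,\beta\colon\R\to[0,1]$ such that $\chi=0$ on $(-\infty,t-14]$, $\chi=1$ on $[t-13,\infty)$, $\beta=1$ on $[0,s]$, and $\beta=0$ on $[2s,\infty)$. Define
\[
X=-\chi(F)\beta(e)\frac{e}{de(W)}\,W\quad\text{on }B-P,
\]
and put $X=0$ elsewhere. By Lemma \ref{lem:compact}, $X$ has compact support in $B$. It is smooth off $P$, and
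\[
de(X)=-\chi\beta e,\qquad|X|\le\chi\beta\,(e/\kappa)^{1/6}.
\]

Along a trajectory, $e$ changes at most exponentially. So trajectories in $B-P$ exist for all time and never meet $P$. Over a bounded time interval, their speed tends uniformly to $0$ as the initial point tends to $P$. Thus $X$ generates a flow of homeomorphisms of $M$ fixing $P$. Since $e$ is monotone along trajectories, every trajectory has length at most
\begin{equation}\label{eq:length}
\int_0^{2s}(u/\kappa)^{1/6}\,\frac{du}{u}=\omega .
\end{equation}

Let $\Phi$ be the time $\log(s/s_0)$ map of this flow, performed simultaneously in the disjoint balls $B$ belonging to the critical points of index $2$. By \eqref{eq:length}, $\Phi$ moves each point by at most $\omega$, however small $s_0$ is. Along a trajectory, $F$ varies by at most $3/1000$.

A trajectory starting in $B\cap\{F>t-12\}$ therefore stays where $\chi=1$, and along it $e$ solves $u'=-\beta(u)u$. The time $\log(s/s_0)$ map of this equation is increasing, and it equals $u\mapsto s_0u/s$ on $[0,s]$. So \eqref{eq:rho} shows that on $\{F>t-12\}$,
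\[
\rho\circ\Phi=\min\{e/s,1\}\ \text{ in }B,\qquad\rho\circ\Phi=1\ \text{ outside }B.
\]
By \eqref{eq:excess} and Lemma \ref{lem:compact}, this function is locally $(21/s)$-Lipschitz.

\emph{Step 3: the cover.}
Take a good cover by $\delta$-balls as in \eqref{eq:packing}. Its image under $\Phi$ is a good cover with a uniformly bounded number of members. Each member has diameter at most $2\delta+2\omega$. Hence the oscillation of $F$ on it is at most
\[
\frac{21(2\delta+2\omega)}{\tau}+\frac{2}{1000}<\frac1{100}.
\]
If a member $\Phi(U_\delta(p))$ lies in $\{F>t-10\}$, then $U_\delta(p)$ lies in $\{F>t-12\}$. The oscillation of $\rho$ on that member is then at most $42\delta/s<1/100$. This proves (M3) and Theorem \ref{thm:exist}. \qed

\section{Marked three-manifolds}

\subsection{Free products}

\begin{lem}\label{lem:elementary}
Let $G=G_1*\cdots*G_a*\langle x_1,\dots,x_b\rangle$ be the free product given by \eqref{eq:prime}. If an automorphism $\varphi$ of $G$ restricts on each $G_i$ to conjugation by an element of $G$, then $\varphi$ is a product of elementary automorphisms, up to an inner automorphism.
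\end{lem}

\begin{proof}
First suppose that no $G_i$ is infinite cyclic. The group $\Gamma$ generated by the elementary automorphisms is normalized by the other generators in Theorem \ref{thm:fr}. So $\varphi=\gamma\psi$, where $\gamma\in\Gamma$ and $\psi$ permutes the $G_i$ and fixes the $x_l$. Like $\varphi$ and $\gamma$, the automorphism $\psi$ restricts to a conjugation on each $G_i$. Distinct factors are not conjugate, and each $G_i$ is its own normalizer. Hence $\psi$ restricts to an inner automorphism of each $G_i$, so $\psi\in\Gamma$.

Otherwise exactly one factor, say $G_1$, is infinite cyclic. We may assume that $\varphi$ is the identity on $G_1$. Replacing $G_1$ by $G_1\times\Z$ gives a larger free product $G'=G*_{G_1}(G_1\times\Z)$. Extend $\varphi$ to $G'$ by the identity on $G_1\times\Z$. By the first case, the extension is a product of elementary automorphisms. Under the retraction $G'\to G$ that kills $\Z$, each of these descends to an elementary automorphism of $G$, and their product descends to $\varphi$.
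\end{proof}

\begin{lem}\label{lem:words}
Let $A_1,A_2$ be groups.
\begin{enumerate}
\item If both are non-trivial, and if $A_1$ and $gA_2g^{-1}$ generate $A_1*A_2$, then $g\in A_1A_2$.
\item If $A_1$ and $g$ generate $A_1*\langle x\rangle$, where $x$ has infinite order, then $g\in A_1x^{\pm1}A_1$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), we may remove an initial $A_1$-syllable and a final $A_2$-syllable from $g$. Suppose that then $g\ne1$. Every non-trivial element of $gA_2g^{-1}$ begins and ends in $A_2$ and has at least five syllables. So the generated subgroup contains no non-trivial element of $A_2$, a contradiction.

In (2), we may remove $A_1$-syllables from both ends of $g$. If at least three syllables remain, then every non-trivial power of $g$ begins and ends in $\langle x\rangle$ and has at least three syllables. The generated subgroup then omits $x$. Hence $g=x^k$, and $k=\pm1$.
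\end{proof}

\subsection{Finiteness of markings}

A \emph{marking} of a sequence of connected spaces $A^m$ is a family of isomorphisms $\theta^{mm'}\colon\pi_1A^m\to\pi_1A^{m'}$ with $\theta^{m'm''}\theta^{mm'}=\theta^{mm''}$.

\begin{prop}\label{prop:marked}
Let $E^m$ be a marked sequence of compact connected oriented $3$-manifolds. Assume either that all are closed, or that each $\partial E^m$ is a torus and the sequence $\partial E^m$ has a marking compatible with the inclusions. Then, after passing to a subsequence, any two terms are related by an orientation-preserving diffeomorphism that induces the marking, and also induces the boundary marking in the second case.
\end{prop}

\begin{proof}
Decompose $E^m$ as in \eqref{eq:prime}, with summands $Q_i^m$. In the bounded case, let $Q_1^m$ contain the boundary. It is a solid torus exactly when $\pi_1\partial E^m\to\pi_1E^m$ is not injective, and this condition does not depend on $m$.

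By the uniqueness of free product decompositions, $a$ and $b$ do not depend on $m$. Moreover, we can number the summands so that $\theta^{mm'}$ takes $\pi_1Q_i^m$ onto a conjugate of $\pi_1Q_i^{m'}$. For the summand with boundary, this follows from the compatibility of the markings. Its group is the peripheral image if it is a solid torus, and otherwise it is the unique factor with a conjugate containing that image.

A free factor meets each of its conjugates by outside elements trivially. Hence we obtain a marking of each sequence $Q_i^m$, and the marking of $Q_1^m$ is compatible with that of the boundary.

After passing to a subsequence, these markings are induced by diffeomorphisms. For closed summands with infinite group, and for summands with incompressible boundary, use Theorem \ref{thm:rigid}(1) and (3). For summands with finite group, Theorem \ref{thm:rigid}(2) leaves finitely many manifolds, each with finitely many markings, so the pigeonhole principle applies. For solid tori, the boundary marking preserves the subgroup generated by the meridian. A diffeomorphism of the boundaries that induces it therefore extends, and the extension induces the marking.

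Pass to a further subsequence on which the diffeomorphisms $Q_i^m\to Q_i^1$ have degree independent of $m$, for each $i$. The resulting maps between terms of this subsequence preserve orientation. Their connected sum is a diffeomorphism $h\colon E^m\to E^{m'}$ that induces the boundary marking.

The automorphism $\theta^{mm'}h_*^{-1}$ restricts to a conjugation on each $\pi_1Q_i^{m'}$. By Lemma \ref{lem:elementary}, it is induced by a composition of slides, handle reversals, and handle exchanges. These preserve orientation and fix the boundary. Composing $h$ with them gives the required diffeomorphism.
\end{proof}

\section{Smooth finiteness of four-manifolds}

Let $M^m$, $m=1,2,\dots$, be closed oriented $4$-manifolds with Morse systems of size at most $C$. We will show that two of them are diffeomorphic. We omit the superscript $m$ when working in one manifold.

\subsection{Fundamental groups from nerves}

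Let $t_1<\dots<t_n$ be the critical values of $F$, and put $t_{n+1}=t_n+21$. After passing to a subsequence, $n$ and the indices of the critical points do not depend on $m$. Put
\begin{align*}
N_j&=F^{-1}(t_j-4),& W_j&=F^{-1}[t_j-4,\,t_{j+1}-4],\\
S_j&=\{t_j-5<F<t_j-3\},& Z_j&=\{t_j-5<F<t_{j+1}-3\}.
\end{align*}
Each $W_j$ is an elementary cobordism from $N_j$ to $N_{j+1}$. The inclusions $N_j\subset S_j$ and $W_j\subset Z_j$ are homotopy equivalences. When the $j$-th critical point has index $2$, we use its function $\rho$ to define
\begin{gather*}
E_j=S_j\cap\{\rho>\tfrac14\},\qquad V_j=S_j\cap\{\rho<\tfrac34\},\qquad T_j=E_j\cap V_j,\\
Y_j=Z_j\cap\{\rho>\tfrac14\},\qquad R_j=Z_j\cap\{\tfrac14<\rho<\tfrac34\}.
\end{gather*}
We call all the sets $S_j,Z_j,E_j,V_j,T_j,Y_j,R_j$ \emph{basic}. We use the following inclusions among them:
\begin{equation}\label{eq:inclusions}
S_j,S_{j+1}\subset Z_j,\qquad T_j\subset E_j,V_j,R_j,\qquad E_j\subset S_j,\qquad E_j,S_{j+1}\subset Y_j .
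\end{equation}
For a basic set $A$ and $i=0,1,2$, let $A^{(i)}$ be obtained by relaxing each defining inequality by $i/100$. The inclusions \eqref{eq:inclusions} persist for each $i$.

\begin{lem}\label{lem:exact}
The inclusions $A^{(0)}\subset A^{(1)}\subset A^{(2)}$ are homotopy equivalences. So is $S_{j+1}\subset Y_j$.
\end{lem}

\begin{proof}
For $S_j$ and $Z_j$, use a gradient flow. In the index $2$ case, $z$ does not vanish on the part of $S_j^{(2)}$ inside the handle chart. So $(F,z/|z|,w)$ are coordinates there. Hence $S_j^{(2)}$ has a product structure $N_j\times(\text{interval})$ in which $F$ is the second coordinate and $\min\{\rho,9/10\}$ depends only on the first. Thus $E_j^{(i)}$, $V_j^{(i)}$, and $T_j^{(i)}$ deformation retract, respectively, onto
\[
N_j\cap\{\rho\ge\tfrac12\},\qquad N_j\cap\{\rho\le\tfrac12\},\qquad N_j\cap\{\rho=\tfrac12\}.
\]
The set $R_j^{(i)}$ is a bundle of discs in $z$ over an annulus in $w$.

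Let $P_j=\{w=0\}$. Pushing $w$ radially outward to $|w|^2\ge1/2$, with $z$ fixed, increases $F$ and keeps it below $t_j+1$. This shows that $Y_j^{(i)}\subset Z_j^{(i)}-P_j$ is a homotopy equivalence. Take a metric that is Euclidean in the chart. Every upward gradient trajectory in $Z_j^{(i)}-P_j$ then reaches $S_{j+1}^{(i)}$. So $S_{j+1}^{(i)}\subset Z_j^{(i)}-P_j$ is a homotopy equivalence as well, and the remaining assertions follow.
\end{proof}

\begin{prop}\label{prop:groups}
After passing to a subsequence, we can match the components of each basic set for different $m$, and mark each resulting sequence of components, compatibly with all the inclusions \eqref{eq:inclusions}.
\end{prop}

\begin{proof}
For a basic set $A$ and $i=0,1$, consider the members of the cover that meet $A^{(i)}$. Let $O_i(A)$ be their union, and let $K_i(A)$ be their nerve. By (M3),
\[
A^{(0)}\subset O_0(A)\subset A^{(1)}\subset O_1(A)\subset A^{(2)} .
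\]
Every component of $O_i(A)$ meets $A^{(i)}$. By Lemma \ref{lem:exact}, all four inclusions are therefore bijective on components. On each component, $\pi_1O_0(A)\to\pi_1A^{(1)}$ is surjective and $\pi_1A^{(1)}\to\pi_1O_1(A)$ is injective. The nerve theorem gives, component by component,
\[
\pi_1A\cong\pi_1K_0(A)\big/\ker\bigl(\pi_1K_0(A)\to\pi_1K_1(A)\bigr).
\]
For an inclusion $A\subset A'$ in \eqref{eq:inclusions}, the maps on components and on fundamental groups are those induced by $K_0(A)\subset K_0(A')$.

Number the members of each cover by integers not exceeding $C$. There are only finitely many possibilities for the list of all the labelled complexes $K_i(A)$. It suffices to pass to a subsequence on which this list is constant.
\end{proof}

In particular, the components of $N_j^m$ and of $W_j^m$ are now matched and marked. We may assume that the components containing the critical points are matched with each other.

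\subsection{Elementary cobordisms}

A diffeomorphism $W_j^m\to W_j^{m'}$ is \emph{admissible} if it takes each boundary component to the matching one and induces the marking on its fundamental group.

\begin{prop}\label{prop:admissible}
After passing to a subsequence, there is an admissible diffeomorphism $W_j^m\to W_j^{m'}$ for all $j,m,m'$.
\end{prop}

\begin{proof}
We treat the finitely many sequences of components one at a time. Let $W$ be a component, with lower boundary $N^-$ and upper boundary $N^+$. If $W$ contains a critical point of index $0$ or $4$, it is a $4$-disc, and any diffeomorphism is admissible.

\emph{No critical point.}
Here $W\cong N^-\times[0,1]$. Apply Proposition \ref{prop:marked} to $N^-$, and take the product with the identity. The result also induces the marking on $N^+$, because both inclusions $N^\pm\subset W$ induce isomorphisms compatible with the markings.

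\emph{Index $1$ or $3$.}
By symmetry, we may assume that $W$ is obtained from $N^-\times[0,1]$ by attaching a $1$-handle. Then $N^+$ is connected, and $\pi_1N^+\to\pi_1W$ is an isomorphism. Apply Proposition \ref{prop:marked} to the one or two components of $N^-$. By the disc theorem, the resulting orientation-preserving diffeomorphisms can be isotoped to match the attaching balls. They then extend to a diffeomorphism $h\colon W^m\to W^{m'}$.

Let $\theta$ be the marking of $W$. The automorphism $\varphi=\theta h_*^{-1}$ restricts to a conjugation on the fundamental group of each component of $N^-$. It suffices to realize $\varphi$ by a diffeomorphism of $W^{m'}$ whose restriction to $N^-$ is isotopic to the identity.

If $N^-$ has two components, then $\pi_1W=A_1*A_2$, where $A_1,A_2$ are their groups. Up to an inner automorphism, $\varphi$ conjugates each $A_i$ by an element of $A_i$. This is clear if one factor is trivial, and otherwise it follows from Lemma \ref{lem:words}(1). We realize $\varphi$ by dragging each foot of the handle around a loop in its component.

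If $N^-$ is connected, then $\pi_1W=A_1*\langle x\rangle$ with $A_1=\pi_1N^-$. We may assume that $\varphi$ is the identity on $A_1$. Lemma \ref{lem:words}(2) gives $\varphi(x)\in A_1x^{\pm1}A_1$. If the exponent is $-1$, we first exchange the feet by an isotopy of $N^-$ and turn the handle over. Dragging the feet around loops then realizes $\varphi$.

\emph{Index $2$.}
Both $N^-$ and $N^+$ are connected. The cobordism $W$ is obtained by attaching a $2$-handle along the solid torus $N^-\cap\{\rho\le1/2\}$, framed by the coordinates $(z/|z|,w)$ \cite[Theorem 3.13]{milnor}. The exterior $E=N^-\cap\{\rho\ge1/2\}$ is identified with a part of $N^+$ by the gradient flow. The sequences $E^m$ and $\partial E^m$ inherit compatible markings from $E_j$ and $T_j$. Proposition \ref{prop:marked} gives diffeomorphisms $h\colon E^m\to E^{m'}$ inducing both.

The kernel of $\pi_1T_j\to\pi_1V_j$ is generated by the $w$-circle, which is the meridian. The kernel of $\pi_1T_j\to\pi_1R_j$ is generated by the $z$-circle, which is the framing curve. By Proposition \ref{prop:groups}, the marking preserves both kernels. After an isotopy, $h$ therefore acts on $\partial E$ by an element of $O(2)\times O(2)$. So it extends over the solid torus and over the handle, giving a diffeomorphism $W^m\to W^{m'}$. This diffeomorphism agrees with $h$ on the copy of $E$ in each of $N^\pm$.

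The homomorphisms $\pi_1E\to\pi_1N^\pm$ are surjective, since $N^\pm$ are Dehn fillings of $E$. They are compatible with the markings. For $N^-$ this comes from $E_j\subset S_j$. For $N^+$ it comes from $E_j\subset Y_j\supset S_{j+1}$, because the flow stays in $Z_j-P_j\simeq Y_j$ and the last inclusion is a homotopy equivalence. Hence our diffeomorphism induces the markings on both $N^-$ and $N^+$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}

Suppose that there is a sequence $M^m$ as above whose terms are pairwise non-diffeomorphic. Pass to the subsequence given by Proposition \ref{prop:admissible}, and choose admissible diffeomorphisms $h_j^m\colon W_j^m\to W_j^1$. For $2\le j\le n$, let
\[
a_j^m,\ b_j^m\colon N_j^m\to N_j^1
\]
be the restrictions of $h_{j-1}^m$ and $h_j^m$, respectively.

The diffeomorphism $a_j^m(b_j^m)^{-1}$ preserves each component of $N_j^1$ and induces the trivial outer automorphism of its fundamental group. By Theorem \ref{thm:kernel}, it lies in one of finitely many isotopy classes. So there are $m\ne m'$ for which these classes agree for all $j$.

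For this pair, $(a_j^{m'})^{-1}a_j^m$ is isotopic to $(b_j^{m'})^{-1}b_j^m$. Thus the diffeomorphisms
\[
(h_j^{m'})^{-1}h_j^m\colon W_j^m\to W_j^{m'}
\]
have isotopic restrictions to their common boundaries. After adjustment in collars, they fit together to a diffeomorphism $M^m\to M^{m'}$. This contradiction proves Theorem \ref{thm:criterion}. \qed

\subsection{Proofs of Theorems \ref{thm:conv} and \ref{thm:upper}}

Let $M$ satisfy $\conv M\ge r$ and $\vol M\le\Lambda$. After multiplying distances by $101/r$, its convexity radius exceeds $100$ and its volume is at most $(101/r)^4\Lambda$. Theorems \ref{thm:exist} and \ref{thm:criterion} now give Theorem \ref{thm:conv}.

In Theorem \ref{thm:upper}, we may assume $K>0$. Then \eqref{eq:whitehead} bounds the convexity radius from below in terms of $K$ and $r$, and Theorem \ref{thm:conv} applies. \qed

\end{document}
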